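\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bF}{\mathbf F}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
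\newcommand{\sU}{\mathsf U}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cc}{\mathrm{c.c.}}
\newcommand{\Ran}{\mathrm{Ran}\,}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\newtheorem{nota}[theo]{Notations}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Hyperbolic boundary problems with repeated amplification: nonlinear instability of weakly stable shock fronts}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A planar shock in the D'yakov--Kontorovich regime is neutrally stable according to linear theory. We prove that, for the two-dimensional Euler equations with a generic equation of state, such a shock is nonlinearly unstable. For every $\alpha>0$ there are smooth, compactly supported disturbances of size $\delta$, measured with any number of derivatives, that lead to exact solutions in which the pressure and the slope of the front oscillate with amplitude at least $\delta^\alpha$. As a consequence, arbitrarily small disturbances produce arbitrarily large corrugations of the front, and there is norm inflation from $H^s$, $s<5/2$, into every H\"older space. No steepening of waves is involved. These results come from a general theorem on weakly stable quasilinear boundary problems, fixed or free, with at least two incoming phases. We show that a wavetrain of amplitude $\mu$ is unstable with growth rate $\mu^{2/3}$, that the instability creates a new wavetrain of amplitude almost $\mu^{2/3}$, and that this step can be repeated any number of times.
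\end{abstract}

\tableofcontents

\section{Introduction}

\qquad We consider quasilinear boundary problems in two space dimensions,
\begin{align}\label{i1}
\begin{split}
&\partial_tu+\partial_{x_1}f_1(u)+\partial_{x_2}f_2(u)=0\text{ in }x_2>\psi(t,x_1),\\
&b(u,\nabla'\psi)=g(t,x_1)\text{ on }x_2=\psi(t,x_1),\\
&(u,\psi)=0\text{ in the past},
\end{split}
\end{align}
where $\nabla'=(\partial_t,\partial_{x_1})$ and the source $g$ is small. The front $\psi$ is an unknown; the case of a fixed boundary, $\psi=0$, is treated at the same time. We are interested in problems of the weakly stable class WR of \cite{BRSZ}. For these the linearization at $0$ has no growing mode, but the Lopatinski determinant has a simple zero at a real frequency $\beta$ in the hyperbolic region. We ask how large the solution can become.

The principal example is a shock in gas dynamics in the regime found by D'yakov \cite{D} and Kontorovich \cite{Ko}, which occurs for instance in van der Waals fluids \cite{BM}. In the linear theory, ripples on such a shock neither grow nor decay. They travel along the front and radiate sound and entropy--vorticity waves. The stability of the shock is therefore a nonlinear question. Linear estimates with loss of one derivative were proved in \cite{C}, and local existence of weakly stable isentropic shocks in \cite{CS}; these results concern short times. In the formal theory of Majda and Rosales \cite{MR}, a ripple of unit wavelength and amplitude $\mu$ steepens on the time scale $1/\mu$ and forms a Mach stem, its amplitude remaining of order $\mu$. In high-frequency scaling, a source of wavelength $\eps$ and amplitude $\eps^2$ produces a response of amplitude $\eps$. Approximate solutions of this type were constructed to all orders in \cite{CW}, where their stability was left open.

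Williams \cite{W} approached that question through a linear model with a large oscillatory coefficient. He proved estimates uniform in $\eps$ when the coefficient has one-sided Fourier spectrum, and found that a resonance between two incoming phases and an outgoing one can amplify the solution a second time. For two-sided spectrum, which is forced when the coefficient is real, his estimate requires a single incoming phase. He asked whether the obstacle to uniform estimates in the quasilinear problem can be overcome.

We show that, for generic problems with two or more incoming phases, amplification repeats without limit and destabilizes the constant state itself. Our results are the following.

\smallskip
(1) For every $\alpha>0$, sources of size $\delta$ in any Sobolev norm can produce smooth solutions of \eqref{i1} of amplitude $\delta^\alpha$ (Theorem \ref{main}).

(2) At high frequency, changing a source of amplitude $O(\eps^2)$ by $O(\eps^M)$, with $M$ arbitrary, can raise the amplitude of the solution from $O(\eps)$ to $\eps^\alpha$ in a time tending to zero (Corollary \ref{hf}).

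(3) For the Euler equations, with no source term at all, a generic D'yakov--Kontorovich shock is nonlinearly unstable (Theorem \ref{euler}).

\smallskip
The closest earlier work, besides \cite{W}, is that of Kilque \cite{Ki}. He showed, for a simplified system of profile equations and a particular resonant configuration of phases, that a small perturbation of the source at a transverse frequency can affect the leading term of the formal expansion. The results here concern exact solutions, and they need no special configuration of phases.

\subsection{A resonant instability}
\qquad The mechanism can be described informally as follows. Let $\phi_0=\beta\cdot(t,x_1)$, and let $\phi_j=\phi_0+\omega_jx_2$ be the characteristic phases, with $\phi_1$ outgoing and $\phi_2,\phi_3$ incoming. There is always a \emph{real} number $\Omega$ such that
\begin{align}\label{i2}
\Omega\phi_2+\phi_3=q\phi_1,\qquad q=1+\Omega.
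\end{align}
When $\Omega$ is irrational, the harmonics of a periodic wavetrain are nonresonant, as required in \cite{CW}. But a perturbation of the wavetrain may contain the frequency $\Omega\beta$, and the Lopatinski determinant vanishes at every multiple of $\beta$.\footnote{The frequency $\Omega\beta$ lies outside the frequency region in which Zahl \cite{Z} obtained uniform estimates for the linear model with two incoming phases.}

Suppose that a wavetrain of frequency $\beta$ and amplitude $\mu$ is present, and let $a_\Omega$, $a_q$ be the boundary amplitudes of perturbations of frequencies $\Omega\beta$, $q\beta$. By \eqref{i2} the first perturbation scatters off the wavetrain into an outgoing wave, which is amplified on reflection. This is the mechanism of \cite{W}, and it gives $\partial_t^2a_q\sim\mu a_\Omega$. Since the wavetrain is real, it also contains the frequency $-\beta$, and an ordinary nonresonant interaction gives $\partial_ta_\Omega\sim\mu a_q$. Together these yield
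\[
\partial_t^3a_q\sim\mu^2a_q.
\]
A nonzero imaginary number always has a cube root with positive real part, so there is growth at the rate $\mu^{2/3}$. This is much faster than steepening.

\subsection{The cascade}
\qquad The growing wave draws its energy from the boundary, and it does not stop when it reaches the size of the wavetrain. It behaves linearly until its own steepening rate is comparable to $\mu^{2/3}$. Hence it can reach the amplitude $\mu^\theta$ for any $\theta>2/3$. At that moment it is itself a wavetrain, of frequency $q\beta$, and it is unstable at the faster rate $\mu^{2\theta/3}$. After $n$ steps the amplitude is $\mu^{\theta^n}$. Each step grows from a seed smaller than any power of $\mu$.

\subsection{Remarks on the proofs}
\qquad Each step is an expansion around a growing mode in the manner of Grenier \cite{G}, built with the tools of geometric optics for amplified waves \cite{CG,CW}. The idea of stacking layers, each amplified by its predecessor, is that of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. In their work the frequency of the layers increases rapidly. Here it changes only by the factor $q$, and it is the amplitude that increases.

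There are two difficulties. First, the frequencies fill a ring generated by $q$, which contains infinitely many resonant triples, and every resonance costs two powers of the slow time scale. We assign to each frequency a \emph{depth}, in such a way that deeper frequencies carry smaller amplitudes and a resonance lowers the depth by exactly one. The resulting spaces are preserved by all the nonlinear terms (section \ref{prof}), and only one feedback loop survives at leading order (section \ref{lin}).

Second, no useful stability estimate is available for passing from approximate to exact solutions. We avoid the need for one. The Lipschitz norm of the approximate solution has a small time integral, so the interior error can be removed by solving a Cauchy problem in the whole plane. This changes the boundary source by a negligible amount (section \ref{casc}). For a shock, the entire source is then realized by a disturbance of the supersonic incoming flow (section \ref{gas}).

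\begin{nota}
The symbols $\lesssim$, $O(\cdot)$, $o(\cdot)$ refer to a small parameter tending to zero, all other parameters being fixed. We write $\cc$ for the complex conjugate of the preceding term.
\end{nota}

\section{Assumptions and main results}

\qquad The maps $f_1,f_2,b$ in \eqref{i1} are real, smooth near the origin, and zero there, and $u\in\RR^N$. Put $A_j=f_j'(0)$, and let $B$, $b_0$, $b_1$ be the derivatives of $b$ at $0$ with respect to $u$, $\partial_t\psi$, $\partial_{x_1}\psi$. For a fixed boundary, one omits everywhere $\psi$, $b_0$, $b_1$, and the scalars $z,z'$ below.

\begin{ass}\label{a1}
There is a smooth symmetric matrix $\Sigma(u)>0$ such that the matrices $\Sigma(u)f_j'(u)$ are symmetric. The matrix $A_2$ is invertible and has $N_+$ positive eigenvalues. The map $b$ takes values in $\RR^{N_++1}$ (in $\RR^{N_+}$ for a fixed boundary).
\end{ass}

For $\zeta=(\sigma,\eta)\in\RR^2$ let $\cA(\zeta)=-A_2^{-1}(\sigma+\eta A_1)$.

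\begin{ass}[Weak stability]\label{a2}
There is $\beta\in\RR^2\setminus0$ with the following properties.

(a) Near $\beta$ we have $\cA(\zeta)=\sum_j\omega_j(\zeta)P_j(\zeta)$, with distinct real eigenvalues $\omega_j$ and smooth spectral projectors $P_j$. The numbers $\nu_j=-\partial_\sigma\omega_j(\beta)$ are nonzero. Let $\cI=\{j:\nu_j>0\}$ and $\cO=\{j:\nu_j<0\}$ be the incoming and outgoing indices. The space $\EE^s(\zeta)=\bigoplus_{j\in\cI}\Ran P_j(\zeta)$ has dimension $N_+$.

(b) The determinant of the map
\[
\cM(\zeta):\ \EE^s(\zeta)\times\RR\ni(v,z')\mapsto Bv+z'(\sigma b_0+\eta b_1)
\]
vanishes at $\beta$, and its $\sigma$-derivative does not.

(c) The map $(v,z')\mapsto Bv+z'b_0$ is bijective when $v$ ranges over the sum of the positive eigenspaces of $A_2$.
\end{ass}

Part (c) is the Lopatinski condition in one space dimension. From now on $\beta=(\sigma,\eta)$, and $\cA$, $\omega_j$, $P_j$, $P_j'=\partial_\sigma P_j$ are evaluated at $\beta$. By (b) and (c), $\eta\ne0$. By (b), the kernel of $\cM(\beta)$ is spanned by one vector $(e,z)$. Setting $e_j=P_je$, (b) also says that
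\[
\bc=B\sum_{j\in\cI}P_j'e_j+zb_0
\]
is not in the range of $\cM(\beta)$. Let $\ell$ be the row vector that annihilates this range and satisfies $\ell\bc=1$. Note that $\ell BP_j=0$ for $j\in\cI$. We put $\be=(e,z\beta)$, $\phi_0=\beta\cdot(t,x_1)$ and $\phi_j=\phi_0+\omega_jx_2$.

\begin{ass}[Generic phases]\label{a3}
The indices can be labelled so that $1\in\cO$ and $2,3\in\cI$, the number
\[
q=\frac{\omega_2-\omega_3}{\omega_2-\omega_1}
\]
is transcendental, and the numbers $\omega_j-\omega_2$, $j\ge3$, are linearly independent over $\QQ(q)$.
\end{ass}

With three phases the last condition is automatic. Relation \eqref{i2} holds with $\Omega=q-1$.

Our last assumption says that the feedback loop is not broken. Define symmetric bilinear maps
\[
Q(\xi,\omega)=A_2^{-1}\big(\xi\eta f_1''(0)+\omega f_2''(0)\big),\qquad Q_j=Q(1,\omega_j),
\]
and put $Z_{jl}=Q(\Omega,q\omega_j-\omega_l)(e_j,e_l)$ and $\vartheta=\nu_2-\nu_1>0$. Let
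\begin{align}
K&=\ell\Big(b''(0)(\be,\be)-z(q+q^{-1})B\cA e-\sum_{j,l\in\cI}\sum_{o\in\cO}\frac{BP_oZ_{jl}}{q\omega_j-\omega_l-\Omega\omega_o}\Big),\label{K}\\
\Theta&=\ell BP_1Q_1\big(Ke_2+\vartheta^{-1}P_2Q_2(e_2,e_2),\,e_3\big).\label{Th}
\end{align}
The denominators are nonzero by Lemma \ref{freq}.

\begin{ass}[Coupling]\label{a4}
The real number $\Theta$ is not zero.
\end{ass}

\begin{rem}\label{scale}
Replace $\beta$ by $\varrho\beta$, $\varrho\in\RR\setminus0$, keeping $e$ fixed. Then $q$, $\nu_j$, $\be$ do not change, $z$ and $\bc$ are divided by $\varrho$, and $\ell$, $K$, $\Theta$ are multiplied by $\varrho$, $\varrho$, $\varrho^3$. Thus the assumptions hold for every nonzero multiple of $\beta$. Assumption \ref{a4} implies $e\neq0$.
\end{rem}

Fix $\kappa\in(0,1/10]$ and a real function $a_0(T,Y)\in C_c^\infty(\RR^2)$ with $a_0(0,0)=1$. For small $h>0$ set
\begin{align}\label{par}
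\begin{split}
&\theta=\frac{2+\kappa}3,\qquad \mu_n=h^{(3-2\kappa)\theta^n},\qquad R=h^{-2-2\kappa},\\
&g_0=2h^{5-2\kappa}(\partial_Ta_0)(h^2t,h^{2+\kappa}x_1)\sin(\phi_0)\,\bc.
\end{split}
\end{align}
Then $\|g_0\|_{H^r}\lesssim h^{3-5\kappa/2}$ for every $r$. Linear theory predicts that the source $g_0$ produces a solution of amplitude $\mu_0$.

\begin{theo}[Repeated amplification]\label{main}
Suppose Assumptions \ref{a1}--\ref{a4} hold, and let $n\ge0$, $r\geq 1$, $M\ge3$ be integers. For all small $h$ there is a $C^\infty$ solution $(u,\psi)$ of \eqref{i1} on $t\le0$, with a source $g$, having the following properties.

(a) The functions $u,\psi,g$ vanish for $t\le-R/2$ and for $|x|\ge CR$, and $\|g-g_0\|_{H^r}\le h^M$.

(b) On the boundary at $t=0$, uniformly for $x_1$ in bounded sets,
\begin{align}\label{peak}
(u,\nabla'\psi)=2\mu_n\cos(q^n\eta x_1)\,\be+o(\mu_n).
\end{align}

(c) We have $\|u\|_{C^r}+\|\psi\|_{C^r}\lesssim\mu_n$ and $\int_{-R}^0\|u(t)\|_{C^r}\,dt=o(1)$.
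\end{theo}

Since $\theta<1$, the exponent of $h$ in $\mu_n$ can be made as small as we please.

\begin{cor}[High frequencies]\label{hf}
Under the same assumptions, let $\alpha\in(0,1)$, $0\le s<5/2$ and $r,M\in\NN$. There are times $T_\eps\to0$ and two families of smooth solutions $u^\eps$, $\tilde u^\eps$ of \eqref{i1} on $t\le T_\eps$, vanishing for $t\le0$, whose sources are $O(\eps^2)$ in $L^\infty$, tend to $0$ in $H^s$, and differ by $O(\eps^M)$ in $H^r$, such that
\[
\|\tilde u^\eps\|_{L^\infty}=O(\eps),\qquad\|u^\eps(T_\eps)\|_{L^\infty}\ge\eps^\alpha,\qquad\|u^\eps(T_\eps)\|_{C^\alpha}\to\infty.
\]
\end{cor}

Thus the difference of two solutions cannot be bounded by $\eps^{-C}$ times a power of the difference of their sources, however many derivatives are allowed. An estimate of that kind is what the uniform linear estimates sought in \cite{W} were meant to provide.

\medskip
We turn to the Euler equations
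\begin{align}\label{E}
\begin{split}
&\partial_t\sU+\partial_{x_1}\sF_1(\sU)+\partial_{x_2}\sF_2(\sU)=0,\qquad \sU=\big(\rho,\rho\bu,\rho(E+\tfrac12|\bu|^2)\big),\\
&\sF_j=u_j\sU+p\,\sG_j,\qquad \sG_1=(0,1,0,u_1),\qquad\sG_2=(0,0,1,u_2).
\end{split}
\end{align}
The internal energy $E(\tau,S)$ is a smooth function of $\tau=1/\rho$ and the entropy, with $p=-E_\tau$, $E_S>0$ and $c^2=\tau^2E_{\tau\tau}>0$. Consider a steady planar shock at $x_2=0$, with constant states $\sU_\pm$ in $\pm x_2>0$ and velocities $(0,u_\pm)$, where
\[
u_->c_-,\qquad0<u_+<c_+,\qquad\tau_+<\tau_-,\qquad S_+>S_-.
\]
Let $\fm=u_\pm/\tau_\pm$ be the mass flux, $\sM=u_+/c_+$, and $\Gamma=\frac{\tau_-}{\tau_+}\frac{\sM^2}{1-\sM^2}$. Let $\fh=\fm^2\,d\tau/dp$, the derivative being taken at $\sU_+$ along the Hugoniot curve of $\sU_-$. The \emph{D'yakov--Kontorovich regime} is
\begin{align}\label{DK}
\frac{1-\Gamma}{1+\Gamma}<\fh<1+2\sM.
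\end{align}
In this regime the polynomial
\begin{align}\label{Del}
\Delta(y)=2\sM y+1-\fh-(1+\fh)\Gamma(1-y^2)
\end{align}
is strictly increasing on $[0,1]$ and has a root $y_*\in(0,1)$. We call the shock \emph{generic} if $\sM y_*$ is transcendental and $\Theta\ne0$, where $\Theta$ is computed with the labelling of section \ref{gas}. Proposition \ref{gen} shows that these conditions hold for almost every value of the second and third derivatives of $E$ at $(\tau_+,S_+)$ for which \eqref{DK} holds.

A \emph{perturbed shock with datum} $v_0\in C_c^\infty(\{x_2<0\})$ is a weak solution $\sU$ of \eqref{E} on $[0,T_*]\times\RR^2$ that equals the planar shock plus $v_0$ at $t=0$, and is smooth up to the boundary on each side of a smooth front $x_2=\psi(t,x_1)$. The solutions below are uniformly close to $\sU_\pm$, with $\nabla'\psi$ small, so they satisfy the Lax and entropy inequalities.

\begin{theo}[Instability of weakly stable shocks]\label{euler}
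Consider a generic planar shock satisfying \eqref{DK}. Let $r\in\NN$ and $\alpha\in(0,1)$.

(a) For every small $\delta>0$ there is a perturbed shock with $\|v_0\|_{W^{r,1}}\le\delta$ and $T_*\le\delta^{-5}$ such that, at time $T_*$, both the slope $\partial_{x_1}\psi$ and the pressure just behind the front vary by at least $\delta^\alpha$ on an interval independent of $\delta$. Moreover $\int_0^{T_*}\|\nabla\sU\|_{L^\infty}dt\to0$ as $\delta\to0$, the norm being taken off the front.

(b) There is a sequence of perturbed shocks with $\|v_0\|_{W^{r,1}}\to0$ and
\[
\sup_{x_1}\psi(T_*,x_1)-\inf_{x_1}\psi(T_*,x_1)\to\infty.
\]

(c) For $0\le s<5/2$ there is a sequence of perturbed shocks with $\|v_0\|_{H^s}\to0$, $T_*\to0$ and $\|\partial_{x_1}\psi(T_*)\|_{C^\alpha}\to\infty$.
\end{theo}

Parts (b) and (c) come from the solutions of part (a) by dilation. The large corrugations in (b) are long and shallow.

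\section{Profiles}\label{prof}

\subsection{Frequencies and depth}
\qquad Let $\Lambda$ be the group of finite sums $\xi=\sum_{i\le1}n_iq^i$ with $n_i\in\ZZ$. Since $q$ is transcendental, the $n_i$ are determined by $\xi$. Define the \emph{depth} by
\[
d(\xi)=1-\min\{i:n_i\neq0\},\qquad d(0)=0.
\]
The elements of depth $0$ form $\ZZ q$, while $1$ and $\Omega$ have depth $1$. For $k=(k_j)\in\Lambda^{\cI}$ put
\[
d(k)=\max_jd(k_j),\qquad\bar k=\sum_jk_j,\qquad k\cdot\omega=\sum_jk_j\omega_j,\qquad k\cdot\phi=\sum_jk_j\phi_j.
\]
We call $\bar k$ the \emph{tangential frequency} of $k$. Clearly
\begin{align}\label{ultra}
d(k+k')\le\max(d(k),d(k')),\qquad d(\bar k)\le d(k).
\end{align}
Let $\iota_j$, $j\in\cI$, be the standard basis of $\RR^\cI$, and let $\iota_1=q^{-1}(\Omega\iota_2+\iota_3)$, so that $\iota_1\cdot\phi=\phi_1$. A nonzero $k$ is called \emph{incoming} if $k=\bar k\iota_j$ with $j\in\cI$, and \emph{outgoing} if $k=\bar k\iota_1$.

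\begin{lem}\label{freq}
Let $k\in\Lambda^\cI\setminus0$. Then $k\cdot\omega=\bar k\omega_j$ if and only if $j\in\cI\cup\{1\}$ and $k=\bar k\iota_j$. If $k$ is outgoing, then $k_2=\Omega k_3\ne0$ and
\[
d(k_2)=d(k_3)=d(k)=d(\bar k)+1.
\]
\end{lem}

\begin{proof}
The equation reads $\sum_{l\in\cI\setminus\{2\}}k_l(\omega_l-\omega_2)=\bar k(\omega_j-\omega_2)$, and $\omega_1-\omega_2=q^{-1}(\omega_3-\omega_2)$. Compare coefficients using Assumption \ref{a3}. For $j\in\cI\cup\{1\}$ this gives $k=\bar k\iota_j$, and for the other $j$ it gives $k=0$. For outgoing $k$ we have $k_3=\bar k/q$ and $k_2=\bar k-\bar k/q$, which proves the last assertion.
\end{proof}

\subsection{Spaces of profiles}
\qquad The slow variables are
\[
T=h^2t\le0,\qquad X=h^2x_2\ge0,\qquad Y=h^{2+\kappa}x_1\in\RR.
\]
Let $\cS$ be the space of families, indexed by small $h$, of functions of $(T,Y,X)$ that are bounded in the Schwartz space of this region. Let $\cP$ be the space of smooth families each of whose derivatives is bounded by a polynomial independent of $h$. We use the same letters for functions of $(T,Y)$. An element of $h^x\cS$ or $h^x\cP$ is said to have \emph{order} $x$; it then has every smaller order too.

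The space $\cS$ is preserved by $\partial_T^{-1}=\int_{-\infty}^T$, by $a\mapsto a(T-\nu X,Y)$ for $\nu>0$, and by the following right inverses of $\partial_X+\nu\partial_T$:
\[
I_\nu F=\int_{X_\nu}^XF(T-\nu(X-X'),Y,X')\,dX',\qquad X_\nu=\begin{cases}0,&\nu>0,\\+\infty,&\nu<0.\end{cases}
\]
Indeed, on the paths of integration $|T-\nu(X-X')|+X'\gtrsim|T|+X$.

A \emph{profile} is a pair of real finite sums
\[
W=(w,\psi)=\Big(\sum_{k\in\Lambda^\cI}w_k(T,Y,X)e^{ik\cdot\phi},\ \sum_{\xi\in\Lambda}\psi_\xi(T,Y)e^{i\xi\phi_0}\Big),
\]
with a set of frequencies independent of $h$. Residuals $\bF=(F,G)$ have the same form, with an interior part $F$ and a boundary part $G$. Since the sums are finite, small divisors play no role. For $k$ or $\xi$ define the weight
\[
m=2+\min(d,2)\in\{2,3,4\}.
\]

\begin{defn}
The space $\cU$ consists of the profiles with coefficients in $\cS$ of the following orders:
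\[
w_k:\ \begin{cases}m(k),&k\text{ incoming},\\2+m(\bar k),&k\text{ outgoing},\\2+m(k),&\text{otherwise},\end{cases}\qquad\quad\psi_\xi:\ m(\xi).
\]
The space $\cU_\cP$ is defined in the same way with $\cP$ in place of $\cS$. The space $\cF$ consists of the residuals with coefficients in $\cS$ of the orders
\[
F_k:\ \begin{cases}4+m(\bar k),&k\text{ outgoing or }k=0,\\2+m(k),&\text{otherwise},\end{cases}\qquad\quad G_\xi:\ 2+m(\xi).
\]
We write $\bF\equiv\bF'$ when $\bF-\bF'\in h^\kappa\cF$.
\end{defn}

The following facts about $\cU_\cP$ are immediate from Lemma \ref{freq}.

\smallskip
(F1) Every $w_k$ has order $m(k)\ge2$. If $k$ is not incoming, $w_k$ has order $\max(4,1+m(k))$.

(F2) If $k$ is outgoing, $k'$ is not incoming, and $d(k)\le\max(d(k'),1)$, then $w_{k'}$ has order $2+m(\bar k)$.

\smallskip
\noindent For (F2), note that $d(\bar k)=d(k)-1\le d(k')$, and that $d(\bar k)\le d(k')-1=d(\bar k')$ when $k'$ is outgoing.

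\subsection{Nonlinear terms}
\qquad Fix a large integer $J$, and let $f_j^J$, $b^J$ be the Taylor polynomials of degree $J$. Until section \ref{exact} we work on $x_2\ge0$ with the polynomial operator
\[
\cN(u,\psi)=\Big(A_2^{-1}\big(\partial_tu+\textstyle\sum_j\partial_{x_j}f^J_j(u)\big),\ \ b^J\big(\sum_{i\le J}\frac{\psi^i}{i!}\partial_{x_2}^iu,\nabla'\psi\big)\big|_{x_2=0}\Big).
\]
Write $\cN(W)=\cL_0W+\sum_{i\ge2}\cN_i(W,\dots,W)$, with $\cL_0$ linear and $\cN_i$ symmetric and $i$-linear. A derivative acting on a profile splits into a \emph{fast} part, falling on the exponential, and a \emph{slow} part, which raises the order by at least $2$.

The wavetrain to be perturbed is
\begin{align}\label{V}
V=h^3\Big(\sum_{j\in\cI}e_je^{i\phi_j},\ \frac zie^{i\phi_0}\Big)+\cc\ \in\cU_\cP.
\end{align}
For $W\in\cU$, let $W^\flat$ consist of the terms $w_k$ with $k$ incoming of depth $0$ and the terms $\psi_\xi$ with $\xi\in\ZZ q$. Let $\cK_1W$ be $2\cN_2(V,W^\flat)$ with the slow derivatives omitted, and let
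\[
\cK_2W=\big(iqh^3Q_1(w_{\Omega\iota_2},e_3)e^{iq\phi_1}+\cc,\ 0\big).
\]
The tangential frequencies of $\cK_1W$ lie in $\ZZ q\pm1$.

\begin{lem}\label{prod}
Let $W\in\cU$.

(a) If $i\ge2$ and $W_2,\dots,W_i\in\cU_\cP$, then $\cN_i(W,W_2,\dots,W_i)\in\cF$. Also $\cK_1W,\cK_2W\in\cF$.

(b) We have $\cN_i(W,V,\dots,V)\in h\cF$ for $i\ge3$, and $2\cN_2(V,W)-\cK_1W-\cK_2W\in h\cF$.
\end{lem}

\begin{proof}
\textbf{1. Part (a), terms that are not outgoing.} An interior term of frequency $k$ is a derivative of a product of at least two coefficients. By \eqref{ultra} one factor has depth at least $d(k)$, so by (F1) the product has order $2+m(k)$. If $k=0$ the derivative is slow, and the order is $6$.

In a boundary term each factor of tangential frequency $\xi'$ has order $m(\xi')$, by (F1) and \eqref{ultra}. Hence a product of tangential frequency $\xi$ has order $2+m(\xi)$.

\textbf{2. Part (a), outgoing terms.} Let $k$ be outgoing, and choose a factor $w_{k'}$ with $d(k')\ge d(k)$. If $k'$ is not incoming, (F2) gives the order $4+m(\bar k)$ for the product. Suppose $k'$ is incoming. If there are at least two other factors, or one that is not incoming, they contribute order $4$, and we are done.

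There remains a product of exactly two incoming factors. Their frequencies must be $k_2\iota_2$ and $k_3\iota_3$, so by Lemma \ref{freq} the order is $2m(k)$. For $d(\bar k)=0$, $d(\bar k)=1$, $d(\bar k)\geq 2$ this equals $6,8,8$, while $4+m(\bar k)$ equals $6,7,8$.

These bounds also apply to $\cK_1W$ and $\cK_2W$, which consist of some of the terms of $2\cN_2(V,W)$.

\textbf{3. Part (b).} Let $k'$ be the frequency of the factor from $W$, and $k$ the frequency of the product. Since $V$ has depth $1$, we have $d(k)\le\max(d(k'),1)$ and $m(k)\le m(k')+1$. With two or more factors $V$ the order is $6+m(k')\ge5+m(k)$. This is at least one more than $\cF$ requires. The same count applies on the boundary.

Now let $i=2$, so that $k=k'\pm\iota_l$ with $l\in\cI$. If $k=0$ the order is $2+3+3$. In all the other terms, slow derivatives gain $h^2$ over the bounds of steps \textbf{1} and \textbf{2} and may be dropped.

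Suppose $k\ne0$ is not outgoing. If $k'$ is not incoming, the order is $4+m(k')\ge3+m(k)$. If $k'$ is incoming and $d(k')\ge1$, the order is $3+m(k')\ge3+m(k)$. The remaining terms are those of $\cK_1W$.

Suppose $k$ is outgoing. If $k'$ is not incoming, (F2) gives the order $5+m(\bar k)$. If $k'$ is incoming, then $k_2=\pm1$ or $k_3=\pm1$. The first case would give $k_3=\pm1/(q-1)$, which is not in $\Lambda$. The second gives $k=\pm q\iota_1$ and $k'=\pm\Omega\iota_2$. These are the terms of $\cK_2W$.

In a boundary term, let $\xi'$ be the tangential frequency of the factor from $W$. If $d(\xi')\ge1$, the order is $3+m(\xi')\geq 3+m(\xi)$. If $d(\xi')=0$, then $\cF$ requires order $5$, and the order is $7$ unless the factor belongs to $W^\flat$.
\end{proof}

\section{The linearized problem near a wavetrain}\label{lin}

\qquad In this section we invert $\cL=\cL_0+\cK_1+\cK_2$ modulo $h^\kappa\cF$ and find its growing mode. Every construction is made for one of each pair of opposite frequencies and completed by conjugation.

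\subsection{Constant coefficients}
\qquad The interior part of $\cL_0$ acts on $w_k$ as
\begin{align}\label{sym}
i(k\cdot\omega-\bar k\cA)+h^2(\partial_X+A_2^{-1}\partial_T)+h^{2+\kappa}A_2^{-1}A_1\partial_Y.
\end{align}
Differentiating $\cA P_j=\omega_jP_j$ in $\sigma$ gives $(\omega_j-\cA)P_j'=(\nu_j-A_2^{-1})P_j$. For $k=\xi\iota_j\ne0$ and $v$ with values in $\Ran P_j$, put
\[
v^\sharp=v+\frac{h^2}{i\xi}P_j'\partial_Tv.
\]
If $v$ has order $x$, it follows that \eqref{sym} maps $v^\sharp$ to $h^2(\partial_X+\nu_j\partial_T)v$ plus a term of order $x+2+\kappa$.

For $\xi\in\Lambda\setminus0$ and $a(T,Y)\in h^{m(\xi)}\cS$, define the radiating wave
\[
\cH_\xi a=\Big(\sum_{j\in\cI}\big(a(T-\nu_jX,Y)e_j\big)^\sharp e^{i\xi\phi_j},\ \frac{za}{i\xi}e^{i\xi\phi_0}\Big)+\cc\ \in\cU.
\]
Since $\cM(\beta)(e,z)=0$, the definition of $\bc$ gives
\begin{align}\label{free}
\cL_0\cH_\xi a\equiv\Big(0,\ \frac{h^2}{i\xi}\partial_Ta\,\bc\,e^{i\xi\phi_0}+\cc\Big).
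\end{align}
The frequency $q$ has a special role. For scalar $a,\gamma\in\cS$ we put
\[
\cH a=\cH_q(h^2a),\qquad\cD\gamma=(0,\ h^4\gamma\,\bc\,e^{iq\phi_0}+\cc),
\]
so that $\cL_0\cH a\equiv\cD(\partial_Ta/iq)$.

\begin{lem}\label{const}
There are real-linear maps $\cE:\cF\to\cU$ and $\gamma:\cF\to\cS$, commuting with multiplication by powers of $h$, such that
\[
\cL_0\cE\bF\equiv\bF+\cD\gamma(\bF).
\]
The map $\cE$ preserves tangential frequencies, and it creates no new interior frequencies except incoming ones and $0$. The function $\gamma(\bF)$ depends only on the terms of tangential frequency $q$. If $\bF$ has only interior terms of frequencies $\pm q\iota_1$, then all coefficients of $\cE\bF$ have order $4$.
\end{lem}

\begin{proof}
\textbf{1. Interior modes $k\ne0$.} Let
\[
\mathsf R_k=\sum_{j:\ k\cdot\omega\ne\bar k\omega_j}\frac{P_j}{i(k\cdot\omega-\bar k\omega_j)}.
\]
If $k$ is neither incoming nor outgoing, take $w_k=\mathsf R_kF_k$. If $k=\bar k\iota_j$, take
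\begin{align}\label{wk}
w_k=\mathsf R_kF_k+\big(h^{-2}I_{\nu_j}P_jF_k\big)^\sharp.
\end{align}
By Lemma \ref{freq} and the remark after \eqref{sym}, this solves the interior equation modulo $h^\kappa\cF$, and $w_k$ has the order required in $\cU$. For incoming $k$, the second term of \eqref{wk} vanishes at $X=0$. Hence every trace $w_k|_{X=0}$ has order $2+m(\bar k)$, and the remaining boundary source
\[
G'_\xi=G_\xi-\sum_{k\ne0,\ \bar k=\xi}Bw_k|_{X=0}
\]
has order $2+m(\xi)$.

\textbf{2. Boundary modes $\xi\ne0$.} Using a fixed right inverse of $\cM(\beta)$ on its range, write
\[
G'_\xi=(\ell G'_\xi)\bc+\cM(\beta)(v,z'),
\]
with $v,z'$ of order $2+m(\xi)$. Add the profile
\[
\Big(\sum_{j\in\cI}P_jv(T-\nu_jX,Y)e^{i\xi\phi_j},\ \frac{z'}{i\xi}e^{i\xi\phi_0}\Big).
\]
This removes the term $\cM(\beta)(v,z')$, with an error in $h^2\cF$. If $\xi\neq\pm q$, remove the other term by adding $\cH_\xi a$ with
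\begin{align}\label{axi}
a=i\xi h^{-2}\partial_T^{-1}\ell G'_\xi,
\end{align}
which has order $m(\xi)$. If $\xi=q$, leave that term and set $\gamma(\bF)=-h^{-4}\ell G_q'$.

\textbf{3. The mean.} We solve
\[
h^2(\partial_X+A_2^{-1}\partial_T)w_0=F_0,\qquad Bw_0|_{X=0}+h^2b_0\partial_T\psi_0=G_0'.
\]
Diagonalize $A_2$ and apply the operators $I_\nu$. By Assumption \ref{a2}(c), the boundary equation then determines the traces of the incoming components and $h^2\partial_T\psi_0$. Since $F_0$ has order $6$ and $G'_0$ has order $4$, we obtain $w_0$ of order $4$ and $\psi_0$ of order $2$. The omitted $Y$-derivatives contribute to $h^\kappa\cF$.

The additional properties can be read off from the construction. For the last one, note that no wave $\cH_{\pm q}$ was added.
\end{proof}

\subsection{The feedback loop}

\begin{prop}\label{loop}
Let $\lambda$ be the root with positive real part of
\[
\lambda^3=-iq^2\Omega\,\Theta/\vartheta.
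\]
(a) For every $\bF\in\cF$ there is $W\in\cU$ with $\cL W\equiv\bF$.

\noindent (b) Let $a=e^{\lambda T}\chi(Y)$ with $\chi\in C_c^\infty(\RR)$. There is $W_*\in\cU$ with $\cL W_*\equiv0$ such that every coefficient of $W_*-\cH a$ has order $3$.
\end{prop}

\begin{proof}
\textbf{1. Reduction to one equation.} For $W\in\cU$ define
\[
W^1=-\cE\cK_1W,\qquad W^2=-\cE\cK_2(W+W^1),\qquad\cT W=W+W^1+W^2.
\]
The tangential frequencies of $W^1$ lie in $\ZZ q\pm1$. Hence $\cK_1W^1=0$ and $\cL_0W^1\equiv-\cK_1W$, and all coefficients of $W^1$ have order $3$. The profile $W^2$ has tangential frequencies $\pm q$ and coefficients of order $4$. Hence $\cK_2W^2=0$ and $\cK_1W^2\in h^2\cF$. Therefore
\begin{align}\label{red}
\cL\cT W\equiv\cL_0W+\cD\gamma\big(-\cK_2(W+W^1)\big).
\end{align}
We compute the right side for $W=\cH a$, with any $a\in\cS$. In steps \textbf{2} and \textbf{3} we omit the variable $Y$, and terms of relative size $h^2$.

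\textbf{2. From frequency $q$ to frequency $\Omega$.} The terms of $-\cK_1\cH a$ with tangential frequency $\Omega=q-1$ are
\begin{align*}
F_{q\iota_j-\iota_l}&=-ih^5a(T-\nu_jX)Z_{jl},\qquad j,l\in\cI,\\
G_\Omega&=-h^5a\,\big(b''(0)(\be,\be)-z(q+q^{-1})B\cA e\big).
\end{align*}
The last term comes from $B\psi\partial_{x_2}u$. Step \textbf{1} of Lemma \ref{const} gives the traces $\mathsf R_kF_k$. Since $\ell BP_j=0$ for $j\in\cI$, we find $\ell G'_\Omega=-h^5Ka$, with $K$ as in \eqref{K}. By \eqref{axi}, $W^1$ contains the wave $\cH_\Omega(-i\Omega h^3K\partial_T^{-1}a)$.

There is a second contribution to the frequency $\Omega\iota_2$, namely the transport term in \eqref{wk} for $j=l=2$. Using $Z_{22}=\Omega Q_2(e_2,e_2)$, we see that the coefficient of $W^1$ at $\Omega\iota_2$ is $h^3v$, where
\[
v(T,X)=-i\Omega\Big(K(\partial_T^{-1}a)(T-\nu_2X)\,e_2+Xa(T-\nu_2X)\,P_2Q_2(e_2,e_2)\Big).
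\]

\textbf{3. Back to frequency $q$.} We have $\cK_2\cH a=0$, and $-\cK_2W^1$ has the coefficient $F_{q\iota_1}=-iqh^6Q_1(v,e_3)$. By \eqref{wk} and the definition of $\gamma$,
\[
\gamma(-\cK_2W^1)=iq\int_0^\infty\ell BP_1Q_1\big(v(T+\nu_1X,X),e_3\big)\,dX.
\]
Now
\[
\int_0^\infty(\partial_T^{-1}a)(T-\vartheta X)\,dX=\frac{\partial_T^{-2}a}\vartheta,\qquad\int_0^\infty Xa(T-\vartheta X)\,dX=\frac{\partial_T^{-2}a}{\vartheta^2}.
\]
Hence $\gamma(-\cK_2W^1)=q\Omega\vartheta^{-1}\Theta\,\partial_T^{-2}a$, with $\Theta$ as in \eqref{Th}. By \eqref{red},
\begin{align}\label{ode}
\cL\cT\cH a\equiv\cD\Big(\frac1{iq}\big(\partial_Ta-\lambda^3\partial_T^{-2}a\big)\Big).
\end{align}
Since $\lambda^3$ is imaginary and nonzero, exactly one of its cube roots has positive real part. For that root $e^{\lambda T}\chi(Y)$ lies in $\cS$ and annihilates the right side of \eqref{ode}. This proves (b), with $W_*=\cT\cH a$.

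\textbf{4. Part (a).} By \eqref{red} and Lemma \ref{const}, $\cL\cT\cE\bF\equiv\bF+\cD\gamma_1$ for some $\gamma_1\in\cS$. By \eqref{ode} it suffices to solve $(\partial_T^3-\lambda^3)a_1=-iq\gamma_1$ in $\cS$ and to add $\cT\cH\partial_T^2a_1$. Each factor $\partial_T-\lambda'$ of this operator maps $\cS$ onto $\cS$. Indeed, Duhamel's formula preserves $\cS$ if we integrate from $-\infty$ when $\mathrm{Re}\,\lambda'\le0$, and from $0$ when $\mathrm{Re}\,\lambda'>0$.
\end{proof}

\section{The cascade and proof of Theorem \ref{main}}\label{casc}

\subsection{Adding a layer}
\qquad The objects of sections \ref{prof} and \ref{lin} depend on the pair $(\beta,h)$, which we now vary. The operator $\cN$ does not depend on it.

\begin{defn}
A \emph{background for $(\beta,h)$} is a profile $U\in V+h^\kappa\cU_\cP$, with $V$ as in \eqref{V}, all of whose frequencies $k_j$ and $\xi$ lie in $q^{-1}\Lambda$.
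\end{defn}

In other words, every nonzero frequency of a background has depth at least $1$.

\begin{prop}[Inductive step]\label{step}
Let $U$ be a background for $(\beta,h)$ and let $M\in\NN$. There is $W\in h^\kappa\cU$ such that
\[
\cN(U+W)-\cN(U)\in h^M\cF
\]
and $U+W$ is a background for $(q\beta,h^\theta)$.
\end{prop}

\begin{proof}
\textbf{1. Iteration.} Put $\Phi(W)=\cN(U+W)-\cN(U)$. For $W\in h^\kappa\cU$ and $Z\in h^x\cU$ with $x\ge\kappa$ we have
\begin{align}\label{it}
\Phi(W+Z)-\Phi(W)-\cL Z\in h^{x+\kappa}\cF.
\end{align}
To see this, expand the left side by multilinearity. Terms containing $Z$ and a further factor $U-V$, $W$ or $Z$ are covered by Lemma \ref{prod}(a). The other terms are covered by Lemma \ref{prod}(b).

Start with $W=h^\kappa W_*$, where $W_*$ is given by Proposition \ref{loop}(b) and $\chi(0)=1$. By \eqref{it}, $\Phi(W)\in h^{2\kappa}\cF$. Whenever $\Phi(W)\in h^x\cF$, Proposition \ref{loop}(a) and \eqref{it} provide $Z\in h^x\cU$ with $\Phi(W+Z)\in h^{x+\kappa}\cF$. After finitely many corrections,
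\[
W\in h^\kappa W_*+h^{2\kappa}\cU,\qquad\Phi(W)\in h^M\cF.
\]

\textbf{2. Change of scale.} Let $h'=h^\theta$, so that $h'^3=h^{2+\kappa}$. Primes will denote objects attached to $(q\beta,h')$. A frequency $k$ becomes $k/q\in(q^{-1}\Lambda)^\cI$. Incoming and outgoing frequencies keep their type, and the depth of each nonzero frequency increases by one. The old slow variables are obtained from the new ones by multiplication by $(h/h')^2$ or $(h/h')^{2+\kappa}$, so $\cP\subset\cP'$. We check the coefficients of $U+W$ in three groups.

First take the incoming frequencies of depth $0$ and the $\psi_\xi$ with $\xi\in\ZZ q\setminus0$. These come from $W$ alone. Up to terms in $h^{2+2\kappa}\cS\subset h'^{3+\kappa}\cP'$, they are
\[
h'^3a(T-\nu_jX,Y)e_j\ \text{ at }q\iota_j,\qquad h'^3\frac{z}{iq}a(T,Y)\ \text{ at }q,
\]
and their conjugates. Since $a(0,0)=1$ and $(h/h')^2\le h'^\kappa$, Taylor's formula shows that these agree with the coefficients of $V'$ modulo $h'^{3+\kappa}\cP'$. This is the order required at depth $1$.

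Next, $\psi_0$ has order $2$, and $h^2\le h'^{2+\kappa}$.

Every other coefficient is assigned an order $x\ge3$ in $\cU_\cP$, and an order at most $x+1$ in $\cU'_{\cP'}$. We have $h^x\le h'^{\,x+1+\kappa}$, because
\[
x(1-\kappa)\ge(2+\kappa)(1+\kappa)\qquad\text{for }x\ge3,\ \kappa\le1/10.
\]
Thus $U+W\in V'+h'^\kappa\cU'_{\cP'}$.
\end{proof}

\begin{prop}[First layer]\label{first}
For every $M\in\NN$ there is $W\in h^{1-2\kappa}\cU$ such that
\[
\cN(W)-h^{1-2\kappa}\cD(\partial_Ta_0/iq)\in h^M\cF
\]
and $W$ is a background for $(q\beta,h^{1-2\kappa/3})$.
\end{prop}

\begin{proof}
Start with $h^{1-2\kappa}\cH a_0$. By \eqref{free} and Lemma \ref{prod}(a), its residual is in $h^{1-\kappa}\cF$. Iterate as above with $U=0$ and with $\cL_0$ in place of $\cL$, using the approximate right inverse
\[
\bF\mapsto\cE\bF-\cH\big(iq\,\partial_T^{-1}\gamma(\bF)\big).
\]
We obtain $W\in h^{1-2\kappa}\cH a_0+h^{1-\kappa}\cU$. All its frequencies have depth $0$, so none is outgoing.

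Let $h'=h^{1-2\kappa/3}$. Then $h'^3=h^{3-2\kappa}$ and $(h/h')^2\le h'^\kappa$. As in the previous proof, the incoming coefficients and the $\psi_\xi$ agree with those of $V'$ modulo $h'^{3+\kappa}\cP'$. The other coefficients have order $5-2\kappa$, and $h^{5-2\kappa}\le h'^{5+\kappa}$.
\end{proof}

\subsection{Exact solutions}\label{exact}
\qquad We use the classical theory of the Cauchy problem for symmetrizable quasilinear systems \cite[Chapter 2]{M}, \cite{BS}. Smooth data in $H^\infty$ give a unique smooth local solution. It propagates at finite speed, and it can be continued as long as it remains in a compact subset of the state space with bounded Lipschitz norm.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
\textbf{1. The approximate solution.} Let $M'$ be large. We take $J$ so large that $\mu_n^J\le h^{M'}$. Apply Proposition \ref{first} with $\beta/q$ in place of $\beta$. By Remark \ref{scale}, the source in that proposition is $g_0$. Then apply Proposition \ref{step} $n$ times. This gives layers $W_0,\dots,W_n$ at the scales
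\[
h_0=h,\qquad h_1=h^{1-2\kappa/3},\qquad h_{j+1}=h_j^\theta\ \ (j\ge1),
\]
with $h_{j+1}^3=\mu_j$. For every $L$, each derivative of $W_j$ is bounded by a constant times
\begin{align}\label{dec}
\mu_j\big(1+h_j^2|t|+h_j^{2+\kappa}|x_1|+h_j^2x_2\big)^{-L}.
\end{align}
Let $(u_a,\psi)=\sum_jW_j$. Choosing the powers $M$ in the two propositions large enough, we have
\[
\cN(u_a,\psi)=(0,g_0)+O(h^{M'})
\]
with all derivatives. Moreover, $(u_a,\psi)$ is a background for $(q^n\beta,h_{n+1})$. Hence $(u_a,\nabla'\psi)$ satisfies \eqref{peak} on $x_2=0$.\footnote{The mean $\psi_0$ enters only through its slow derivatives.}

By \eqref{dec}, the layers are $O(h^\infty)$ where $|(t,x)|\ge R/4$. We may therefore cut them off to $|(t,x)|\le R/2$ without affecting these statements. Next, extend $u_a$ smoothly to $x_2<0$, with support in $x_2\ge-1$, by Seeley's operator \cite{Se}, which is bounded in each $C^{r'}$. Since $\mu_j/h_j^2\le h_j^\kappa$, for every $r'$ we have
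\begin{align}\label{int}
\|u_a\|_{C^{r'}}+\|\psi\|_{C^{r'}}\lesssim\mu_n,\qquad\int_{-R}^0\|u_a(t)\|_{C^{r'}}dt\lesssim h_n^\kappa.
\end{align}
Here the norms include time derivatives. By Taylor's formula and the choice of $J$,
\begin{align}\label{bd}
b(u_a|_{x_2=\psi},\nabla'\psi)=g_0+O(h^{M'})
\end{align}
with all derivatives.

\textbf{2. The interior error.} Let $f_a=\partial_tu_a+\sum_j\partial_{x_j}f_j(u_a)$. Each derivative of $f_a$ is bounded everywhere, and is $O(h^{M'})$ on $x_2\ge0$. By Taylor's formula at $x_2=0$, each derivative is also $O(h^{M'})$ on $x_2\ge-2\mu_n^{1/2}$. Choose a smooth $\chi_1$ equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$, and put
\[
\tilde f_a=\chi_1(x_2/\mu_n^{1/2})f_a.
\]
For small $h$ we have $|\psi|\le\mu_n^{1/2}$, so $\tilde f_a=f_a$ on $x_2\ge\psi$. Fix $r'=r+3$. Given any $M''$, we can choose $M'$ so that all derivatives of $\tilde f_a$ of order at most $r'$ are $O(h^{M''})$ in $L^\infty_t(L^2_x\cap L^\infty_x)$.

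\textbf{3. A Cauchy problem.} On the whole plane solve
\[
\partial_tu+\textstyle\sum_j\partial_{x_j}f_j(u)=f_a-\tilde f_a,\qquad u=0\text{ for }t\le-R/2.
\]
The difference $v=u-u_a$ satisfies
\[
\partial_tv+\textstyle\sum_jf_j'(u)\partial_{x_j}v=-\tilde f_a-\sum_j\big(f_j'(u)-f_j'(u_a)\big)\partial_{x_j}u_a.
\]
As long as $\|v\|_{H^{r'}}$ is small, the energy estimate with symmetrizer $\Sigma(u)$ gives
\[
\|v(t)\|_{H^{r'}}\le C\exp\Big(C\int_{-R}^t\big(\|u_a\|_{C^{r'+1}}+\|v\|_{H^{r'}}+\|\tilde f_a\|_{H^{r'}}\big)\Big)\int_{-R}^t\|\tilde f_a\|_{H^{r'}}.
\]
By \eqref{int} and a continuity argument, $u$ exists and is smooth up to $t=0$, and $\|v(t)\|_{H^{r'}}\lesssim Rh^{M''}$. Using the equation for the time derivatives, $v=O(Rh^{M''})$ in $C^r$. By finite propagation speed, $u=0$ for $|x|\ge CR$.

\textbf{4. Conclusion.} On $x_2>\psi$, the function $u$ solves the interior equation of \eqref{i1} exactly. Define $g=b(u|_{x_2=\psi},\nabla'\psi)$. By \eqref{bd} and step \textbf{3}, part (a) holds if $M'$ and $M''$ are large. Part (c) follows from \eqref{int}. Part (b) follows from step \textbf{1}, since $u|_{x_2=\psi}-u_a|_{x_2=0}=O(\mu_n^2)$.
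\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{hf}}]
Problem \eqref{i1} is invariant under the change
\begin{align}\label{dil}
u^\eps(t,x)=u\Big(\frac t\eps-R,\frac x\eps\Big),\qquad\psi^\eps(t,x_1)=\eps\psi\Big(\frac t\eps-R,\frac{x_1}\eps\Big),
\end{align}
with $g$ transformed like $u$. Take $\eps=h^{2+3\kappa}$, so that $T_\eps=\eps R=h^\kappa$. We have $h^{5-2\kappa}\le\eps^2$ and $\mu_0\le\eps$. The $H^s$ norm of the new source is at most a constant times
\begin{align}\label{Hs}
\eps^{1-s}h^{3-5\kappa/2}=h^{5-2s+O(\kappa)},
\end{align}
which tends to $0$ if $\kappa$ is small. Obtain $\tilde u^\eps$ from Theorem \ref{main} with $n=0$. Obtain $u^\eps$ with $n$ so large that $\mu_n\ge\eps^{\alpha/2}$. In both cases take the parameters $r$ and $M$ of the theorem large. By \eqref{peak}, $u^\eps(T_\eps)$ varies by a multiple of $\mu_n$ over a distance $O(\eps)$, which gives the lower bounds.
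\end{proof}

\section{Shock fronts and proof of Theorem \ref{euler}}\label{gas}

\qquad Write the downstream state as $\sU=\sU_++u$, and set
\begin{align}\label{RH}
b(u,\nabla'\psi)=\partial_t\psi\,(\sU-\sU_-)+\partial_{x_1}\psi\,(\sF_1(\sU)-\sF_1(\sU_-))-(\sF_2(\sU)-\sF_2(\sU_-)).
\end{align}
The equation $b=0$ is the Rankine--Hugoniot condition with upstream state $\sU_-$. Assumption \ref{a1} holds with $N=4$ and $N_+=3$, and $B=-A_2$.

\subsection{Verification of the assumptions}

\begin{prop}\label{gen}
Suppose \eqref{DK} holds.

(a) Assumption \ref{a2} is satisfied. There are three phases: outgoing acoustic ($j=1$), entropy--vorticity ($j=2$), and incoming acoustic ($j=3$). We have
\[
q=\frac{1-\sM y_*}{1+\sM y_*},\qquad z\ne0,\qquad dp(e)\ne0.
\]

(b) Fix $\sU_\pm$, $p_\pm$, and the values of $E_S$ and $E_{\tau\tau}$ at $(\tau_+,S_+)$. Then $q$ is transcendental for all but countably many values of $E_{\tau S}(\tau_+,S_+)$.

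(c) Fix also $E_{\tau S}(\tau_+,S_+)$. Then $\Theta$ is the product of two nonconstant affine functions of the third derivatives of $E$ at $(\tau_+,S_+)$.
\end{prop}

\begin{proof}
In this proof $\rho,c$ and all differentials are evaluated at $\sU_+$.

\textbf{1. The phases.} Take $\sigma>0$ with $\sigma^2>(c^2-u_+^2)\eta^2$, and define $y\in(0,1]$ by
\[
\sigma^2y^2=\sigma^2-(c^2-u_+^2)\eta^2.
\]
The eigenvalues of $\cA(\sigma,\eta)$ are
\[
\omega_1=\frac{\sigma(u_++cy)}{c^2-u_+^2},\qquad\omega_2=-\frac\sigma{u_+},\qquad\omega_3=\frac{\sigma(u_+-cy)}{c^2-u_+^2},
\]
and $\omega_2$ is double and semisimple. Since $\partial_\sigma(\sigma y)=1/y\ge1$, we have $\nu_1<0<\nu_2,\nu_3$. Also $q=(1-\sM y)/(1+\sM y)$.

Let $\bk=(\eta,\omega_1)$ and $\hat\sigma=\sigma+u_+\omega_1$. The covector
\[
l=\hat\sigma\,dp-\rho c^2\,\bk\cdot d\bu
\]
annihilates the range of $\sigma+\eta A_1+\omega_1A_2$, which is $A_2\EE^s$. The Euler equations in the variables $(p,\bu,S)$ give
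\begin{align}\label{lA}
lA_2=-c\sigma y\,dp+\rho c^2\sigma\,du_2-\rho c^2u_+\eta\,du_1.
\end{align}

\textbf{2. The Lopatinski determinant.} Let $v=A_2^{-1}(\sigma b_0+\eta b_1)$. This is the first variation of the state behind a plane shock with $\nabla'\psi=(\sigma,\eta)$. The determinant of $\cM$ is a smooth nonzero multiple of $lA_2v$.

Across a plane shock with unit normal $\mathbf n$ and mass flux $\fm$, the pair $(\tau,p)$ lies on the Hugoniot curve $E-E_-+\frac12(p+p_-)(\tau-\tau_-)=0$, and
\[
\fm^2=\frac{p-p_-}{\tau_--\tau},\qquad\bu-\bu_-=-\fm(\tau_--\tau)\mathbf n.
\]
The first variations of $\fm$ and $\mathbf n$ are $-\sigma/\tau_-$ and $(-\eta,0)$. Therefore
\begin{align}\label{var}
\begin{split}
&dp(v)=-\frac{2(u_--u_+)\sigma}{(1+\fh)\tau_-},\qquad E_S\,dS(v)=\tfrac12(\tau_--\tau_+)(1+\fh)\,dp(v),\\
&du_1(v)=(u_--u_+)\eta,\qquad du_2(v)=-\frac{1-\fh}{2\fm}\,dp(v).
\end{split}
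\end{align}
Note that $1+\fh>0$ by \eqref{DK}. Inserting \eqref{var} in \eqref{lA} gives
\[
lA_2v=-\frac{c^2\sigma}{2u_+}\,dp(v)\,\Delta(y),
\]
with $\Delta$ as in \eqref{Del}. Choose $\beta$ with $y=y_*$. The root $y_*$ is simple and $\partial_\sigma y\ne0$ there, so Assumption \ref{a2}(b) holds. Assumption \ref{a2}(c) follows from $\Delta(1)\ne0$. We may take $(e,z)=(v,1)$, and $\ell$ is a nonzero multiple of $l$. This proves (a).

Since $dp(e_2)=dS(e_3)=0$, we also obtain from \eqref{var} that
\begin{align}\label{nz}
dp(e_3)\ne0,\qquad dS(e_2)\ne0.
\end{align}

\textbf{3. Part (b).} We have $\fm^2d\tau=-\sM^2dp-\fm^2(E_{\tau S}/E_{\tau\tau})dS$. With \eqref{var} this yields
\[
\frac{\fh+\sM^2}{1+\fh}=-\frac{(p_+-p_-)E_{\tau S}}{2E_SE_{\tau\tau}}.
\]
The numbers $\sM$ and $\Gamma$ are fixed. So $q$ determines $y_*$, the equation $\Delta(y_*)=0$ determines $\fh$, and $\fh$ determines $E_{\tau S}$. There are only countably many algebraic numbers $q$.

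\textbf{4. Factorization of $\Theta$.} The states with $p=p_+$ and $\sigma+\eta u_1+\omega_2u_2=0$ form a surface tangent to $\Ran P_2$. On it, $\sigma\sU+\eta\sF_1+\omega_2\sF_2$ is constant. Differentiating twice along a curve tangent to $e_2$ gives $P_2Q_2(e_2,e_2)=0$. Also $\ell BP_1A_2^{-1}=\ell BA_2^{-1}=-\ell$. Hence
\[
\Theta=KK',\qquad K'=-\ell\,(\eta\sF_1''+\omega_1\sF_2'')(e_2,e_3).
\]

\textbf{5. Part (c).} Add to $E$, near $(\tau_+,S_+)$, a cubic form $\pi$ in $(\tau-\tau_+,S-S_+)$. This does not change the linearized problem. As a function of $\sU$, the pressure changes by $-\pi_\tau$ plus terms of third order. So its Hessian changes by a form
\[
\Pi=\pi_1\,dp\otimes dp+\pi_2(dp\otimes dS+dS\otimes dp)+\pi_3\,dS\otimes dS,
\]
in which $\pi_1,\pi_2,\pi_3$ can be prescribed arbitrarily. Then $\sF_j''$ changes by $\Pi\,\sG_j$, and $b''(0)(\be,\be)$ changes by $-\Pi(e,e)\sG_2$. Thus $K$ and $K'$ are affine in $(\pi_1,\pi_2,\pi_3)$.

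Let $\sG=\eta\sG_1+\omega_1\sG_2$. Since $dp(\sG)=0$ and $d\bu(\sG)=\bk/\rho$, we have $l\sG=-c^2|\bk|^2$. Hence $\ell\sG\ne0$. By \eqref{nz},
\[
\partial_{\pi_2}K'=-dS(e_2)\,dp(e_3)\,\ell\sG\ne0.
\]
In the sum in \eqref{K}, only the term $j=l=3$ depends on $\pi_1$. Therefore
\[
\partial_{\pi_1}K=dp(e_3)^2\Big(-\ell\sG_2+\frac{\ell(\eta\sG_1+\omega_3\sG_2)}{\omega_3-\omega_1}\Big)=\frac{dp(e_3)^2\,\ell\sG}{\omega_3-\omega_1}\ne0.\qedhere
\]
\end{proof}

In particular, a generic shock satisfies Assumptions \ref{a1}--\ref{a4}.

\subsection{Removal of the source}

\begin{proof}[\textbf{Proof of Theorem \ref{euler}}]
We may assume $r\ge3$. Take $(u,\psi,g)$ from Theorem \ref{main}, with $b$ as in \eqref{RH} and with $r+4$ in place of $r$. Put $\eps_*=h^{3-5\kappa/2}$. Then
\[
\|g\|_{H^{r+2}}\lesssim\eps_*,\qquad\eps_*R=h^{1-9\kappa/2}\to0.
\]

\textbf{1. The upstream trace.} The Rankine--Hugoniot conditions hold with upstream trace $\sU_-+v^\flat$ if and only if
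\[
\sF_2(\sU_-+v^\flat)-\sF_2(\sU_-)-\partial_t\psi\,v^\flat-\partial_{x_1}\psi\,\big(\sF_1(\sU_-+v^\flat)-\sF_1(\sU_-)\big)=-g.
\]
The matrix $\sF_2'(\sU_-)$ is invertible. By the implicit function theorem, $v^\flat$ is a smooth function of $(g,\nabla'\psi)$ that vanishes when $g=0$. Hence $\|v^\flat\|_{H^{r+2}}\lesssim\eps_*$. Extend $v^\flat$ and $\psi$ smoothly to $t>0$, with support in $t\le1$ and with the same bounds.

\textbf{2. The upstream flow.} Since $u_->c_-$, all eigenvalues of $\sF_2'(\sU_-)$ are positive. So near $\sU_-$ the Euler equations are symmetrizable hyperbolic with $x_2$ as the evolution variable. We solve them in the direction of decreasing $x_2$, with data $\sU_-+v^\flat$ on the front, and call the solution $\sU_-+v$.

To do this, set $x_2=\tilde x_2+\chi(\tilde x_2)\psi$, where $\chi(0)=1$ and $\chi=0$ for $\tilde x_2\le-1$. The coefficients depend on $\psi$ only in a strip of unit width. The energy estimate therefore gives a smooth solution for $-c_1/\eps_*\le\tilde x_2\le0$, with some $c_1>0$ and
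\[
\|v(\cdot,\tilde x_2)\|_{H^{r+2}(\RR^2_{t,x_1})}\lesssim\eps_*.
\]
By the equation, normal derivatives obey the corresponding bounds. Thus $\|v\|_{C^r}\lesssim\eps_*$, and the traces on the front of all derivatives of order at most $r$ are $O(\eps_*)$ in $L^2$.

The planes $t-c_2x_2=\text{const}$ are spacelike for small $c_2>0$. By finite propagation speed, $v=0$ where $t-c_2x_2\ge2$. Hence, on $t\ge-R$, the function $v$ is supported in $|x|\le CR$. As $R\ll1/\eps_*$, it extends by zero to a solution on all of $\{t\ge-R,\ x_2\le\psi\}$. It vanishes near the front at $t=-R$, because $v^\flat=0$ for $t\le-R/2$.

\textbf{3. The initial datum.} Apply the energy identity in the variable $t$, on the region $x_2<\psi$, to the derivatives of $v$ of order at most $r$. Integrate backward from $t=2$, where $v=0$. The flux through the front is $O(\eps_*^2)$, so
\[
\|v(t)\|_{H^r}^2\lesssim\eps_*^2+\eps_*\int_t^2\|v(t')\|_{H^r}^2dt'.
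\]
Since $\eps_*R\to0$, the function $v_0=v(-R)$ satisfies
\begin{align}\label{v0}
\|v_0\|_{H^r}\lesssim\eps_*,\qquad\|v_0\|_{W^{r,1}}\lesssim R\eps_*=h^{1-9\kappa/2}.
\end{align}
The states $\sU_-+v$ and $\sU_++u$, separated by the front $\psi$, form an exact weak solution of \eqref{E} for $-R\le t\le0$. After a translation in time this is a perturbed shock with datum $v_0$ and $T_*=R$.

\textbf{4. Part (a).} Take $\kappa=1/10$ and $\delta=h^{1/2}$. For small $\delta$ we have $\|v_0\|_{W^{r,1}}\le\delta$ and $R\le\delta^{-5}$. Choose $n$ with $\mu_n\ge\delta^{\alpha/2}$. Since $z\eta\ne0$ and $dp(e)\ne0$, the lower bounds follow from \eqref{peak}. The integral of the Lipschitz norm tends to zero by Theorem \ref{main}(c) and $\eps_*R\to0$.

\textbf{5. Parts (b) and (c).} For (b), choose $n$ with $\mu_n\ge\delta^{1/8}$, and dilate as in \eqref{dil} with $\eps=\delta^{-1/4}$. The norm of the datum in $W^{r,1}$ is at most $\eps^2\delta=\delta^{1/2}$. Integrating \eqref{peak} in $x_1$ shows that the oscillation of the front is at least a constant times $\eps\mu_n\ge\delta^{-1/8}$.

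For (c), take $\kappa$ small and $\eps=h^{2+3\kappa}$, and choose $n$ with $\mu_n\ge\eps^{\alpha/2}$. Then $T_*=h^\kappa$. By \eqref{v0}, the $H^s$ norm of the datum is bounded as in \eqref{Hs}. By \eqref{peak}, the $C^\alpha$ norm of the slope is at least a constant times $\eps^{-\alpha}\mu_n$.
\end{proof}

\section{Discussion}

\qquad Theorem \ref{euler} shows that a generic D'yakov--Kontorovich shock is unstable in the sense of Lyapunov, for the shape of the front and in every H\"older norm, and that the amplitude of the solution admits no bound by a power of the size of the data. The mechanism differs from that of \cite{MR}, since it is complete before any wave has time to steepen. The theorem does not assert that every small disturbance grows. Nor does it contradict the amplitude equation of \cite{MR,CW}, whose periodic solutions do not contain the frequency $\Omega\beta$.

We have not proved that the pressure departs from $p_+$ by an amount independent of $\delta$. The amplitude $\delta^\alpha$ still tends to zero. A layer growing over a wavetrain of fixed amplitude has only a bounded time in which to grow, so its seed could not be supplied by data tending to zero. Reaching order one seems to require that the flow generate its own seeds.

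Two of the hypotheses deserve comment. Transcendence of $q$ serves to exclude further resonances. It fails only on a countable set, and we expect, but do not prove, that the exceptional shocks are unstable as well. The presence of two incoming phases, on the other hand, is essential to \eqref{i2}. This agrees with the uniform estimate of \cite{W} for one incoming phase, and it means that our argument gives no information on the kink modes of vortex sheets \cite{AM}.

\end{document}
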